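\documentclass[11pt]{article}

\usepackage{cite}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{geometry}
\usepackage{enumerate,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\intd}{\,\mathrm{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Bs}{B_{\mathrm{sym}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title{Spherical symmetry of the electroweak sphaleron barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
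  We prove that, at zero mixing angle and for every Higgs mass, the
  energy barrier between topologically distinct vacua of the
  electroweak theory equals the barrier computed over spherically
  symmetric paths, and that it is the energy of a spherically
  symmetric solution. The proof turns an arbitrary non-contractible
  path into a symmetric one with an arbitrarily small increase of its
  maximal energy. The symmetric fields are read off from the ground
  state of the covariant Laplacian on concentric spheres, and their
  energy is controlled by sharp spectral inequalities for $SU(2)$
  connections on $\Sph^2$. A degree argument selects the centers of
  the spheres in such a way that the new path is again
  non-contractible.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:introduction}

When a physical system has several stable states, the rate of
thermally activated transitions between them is governed by the energy
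barrier that separates them. Mathematically, the barrier is a mountain
pass level: one maximizes the energy along a path that joins the two
states and then minimizes over all paths. Every trial path gives an
upper bound, and in field theories such paths are almost always drawn
from a symmetric ansatz. A matching lower bound must deal with all
paths at once, and it is usually out of reach.

A prominent instance of this difficulty occurs in the electroweak
theory. Its vacua are labeled by an integer, and transitions between
them violate the conservation of baryon number \cite{thooft76}. The
height of the barrier sets the exponential rate of these transitions
in the broken phase, and it is therefore a basic input for theories of
the matter--antimatter asymmetry of the universe \cite{kuzmin85}. At
zero mixing angle the bosonic fields are an $SU(2)$ connection and a
Higgs doublet. We identify $SU(2)$ with the unit quaternions, so that
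the connection is a one-form $A$ on $\R^3$ with values in $\im\HH$ and
the doublet is a map $\Phi:\R^3\to\HH$. The static energy is then
\begin{align}
  \label{eq:E}
  E(A,\Phi)=\int_{\R^3}\Big(|F|^2+|D\Phi|^2+V(|\Phi|^2)\Big)\intd x,
  \qquad V(|\Phi|^2)=\frac{M^2}{4}\big(|\Phi|^2-1\big)^2,
\end{align}
where $D\Phi=d\Phi+A\Phi$, $F=dA+A\wedge A$ and
$|F|^2=\sum_{i<j}|F_{ij}|^2$. The only parameter is the ratio
$M=m_H/m_W\geq0$ of the Higgs and $W$ boson masses.

The energy is invariant under the gauge transformations
$(A,\Phi)\mapsto(gA\bar g-dg\,\bar g,g\Phi)$ with
$g:\R^3\to\Sph^3$. In particular, it vanishes on the {\em vacua}
$(-dg\,\bar g,g)$. By a {\em path of degree $n$} we mean a family
$(A_s,\Phi_s)_{s\in[0,1]}$ that is smooth in $(s,x)$, equals $(0,1)$
outside of a fixed ball, starts at $(0,1)$ and ends at a vacuum with
$\deg g=n$. For $n\neq0$ this is a non-contractible loop of
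configurations modulo gauge. The corresponding barrier is
\begin{align}
  \label{eq:Bn}
  B_n:=\inf\Big\{\max_{s\in[0,1]}E(A_s,\Phi_s):\ (A_s,\Phi_s)
  \text{ is a path of degree }n\Big\}.
\end{align}
By density, the value is the same if one admits all paths with these
endpoints along which $(A_s,\Phi_s-1)$ is continuous in $H^1(\R^3)$.

The min-max problem over non-contractible loops was posed by Manton
\cite{manton83}, following the work of Taubes on monopoles
\cite{taubes82}. Klinkhamer and Manton \cite{klinkhamer84} proposed
that the top of the barrier is a spherically symmetric solution found
earlier by Dashen, Hasslacher and Neveu \cite{dashen74}, and they
called it the {\em sphaleron}. Existence and instability of this
solution were proved by Burzlaff \cite{burzlaff84}, and a symmetric
path through it was computed in \cite{akiba88}. Kunz and Brihaye
\cite{kunz89} and Yaffe \cite{yaffe89} then found numerically that for
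$M$ above approximately $12$ the sphaleron is undercut by a pair of
{\em bisphalerons}, which break parity but are still spherically
symmetric. Computations without a symmetry ansatz reproduce the
symmetric solutions \cite{garcia96,general26}. However, as far as we
know, it has remained open for every value of $M$ whether a path
without symmetry can pass below all the symmetric ones. The example of
parity shows that a symmetry of the energy need not be inherited by
the lowest saddle.

For scalar problems, symmetry of mountain pass solutions can be
obtained from rearrangements \cite{vanschaftingen05}. These tools are
not available for fields that carry topological information, where
even the symmetry of minimizers is delicate. For the Ginzburg--Landau
energy it was established by Mironescu in the plane \cite{mironescu96}
and by Millot and Pisante in space \cite{millot10}. In the presence of
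an abelian gauge field, the symmetry of the planar degree-one
minimizer for all couplings was obtained only in the recent preprint
\cite{murakami26}. The problem \eqref{eq:Bn} has two further
difficulties: the gauge group is non-abelian, and a symmetrization has
to act on a whole path while preserving its homotopy class.

Here we show that non-symmetric paths do not lower the barrier. We
identify $\R^3$ with $\im\HH$ and call $(A,\Phi)$ {\em spherically
  symmetric} if, for every unit quaternion $q$, its pullback under the
rotation $x\mapsto qx\bar q$ is $(qA\bar q,q\Phi\bar q)$. We let $\Bs$
be the infimum of the maximal energy over all paths of odd degree that
consist of spherically symmetric configurations.

\begin{theorem}
  \label{thm:main}
  Let $M\geq0$. Then
  \begin{align}
    B_n=\Bs>0\qquad\text{for all }n\in\Z\setminus\{0\}.
  \end{align}
  Furthermore, the Euler--Lagrange equations of \eqref{eq:E} have a
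  spherically symmetric solution, smooth up to a gauge transformation,
  whose energy equals this common value.
\end{theorem}

\noindent The theorem covers the physical mass ratio $M\approx1.56$ as
well as the bisphaleron regime. It identifies the barrier with the
mountain pass level of a functional of two complex functions of one
variable, see \eqref{eq:I} below.

To prove it, we restrict the fields to concentric spheres and describe
each restriction by three numbers. The first is the $L^2$ average of
$|\Phi|$. Symmetrization by such averages, combined with the
Poincar\'e inequality on the sphere, goes back to Lieb and Loss
\cite{lieb94} and was developed further by Ignat, Nahon and Nguyen
\cite{ignat23}. The other two numbers come from the lowest eigenvalue
of the covariant Laplacian and from the angle between $\Phi$ and its
ground state. The centers are chosen so that $\Phi$ is orthogonal to
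the ground state on one of the spheres. This use of topology to
enforce an orthogonality condition is in the spirit of Hersch
\cite{hersch70}.

\begin{remark}
  Theorem \ref{thm:main} does not say which of the spherically
  symmetric solutions realizes the barrier. According to the numerical
  results in \cite{kunz89,yaffe89}, it is the Klinkhamer--Manton
  sphaleron for $M\lesssim12$ and a bisphaleron beyond. We do not
  address this question about ordinary differential equations. At
  non-zero mixing angle the sphaleron is only axially symmetric
  \cite{kleihaus91}, and the theorem is not expected to hold in the
  above form.
\end{remark}

\section{Setup and strategy}
\label{sec:setup}

Let $r=|x|$ and $\omega=x/|x|\in\im\HH$. Since $\omega^2=-1$, we may
read a complex number $a+ib$ as the quaternion $a+b\omega$. With this
convention, a spherically symmetric configuration in the radial gauge
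has the form \cite{witten77,yaffe89}
\begin{align}
  \label{eq:ansatz}
  A=\tfrac12\big(\psi(r)-1\big)\,\omega\,d\omega,\qquad \Phi=H(r),
\end{align}
with complex valued $\psi$ and $H$ such that $\psi(0)=1$. Its energy
is
\begin{align}
  \label{eq:I}
  I(\psi,H)=4\pi\int_0^\infty\left(\frac12|\psi'|^2
  +\frac{(1-|\psi|^2)^2}{4r^2}+r^2|H'|^2
  +\frac12|H-\psi\bar H|^2+r^2V(|H|^2)\right)\intd r .
\end{align}
The symmetric gauge transformation $\exp(f(r)\omega)$ replaces
$(\psi,H)$ by $(e^{2if}\psi,e^{if}H)$ and adds the radial component
$-f'\omega\,dr$ to $A$. We fix a smooth function $\eta_0$ with
$\eta_0=0$ near $r=0$ and $\eta_0=1$ for $r\geq1$. If
$(\psi,H)=(e^{2i\vartheta},e^{i\vartheta})$ for large $r$, then the
transformation
\begin{align}
  \label{eq:gauge}
  \exp\big(-\vartheta\,\eta_0(r)\,\omega\big)
\end{align}
makes the configuration equal to $(0,1)$ near infinity. For
$(\psi,H)\equiv(1,-1)$ and $\vartheta=\pi$ it produces a smooth vacuum
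of degree $\pm1$, which we denote by $\mathsf v_1$. We also write
$\mathsf v_0:=(0,1)$.

The core of the paper is the following symmetrization of paths.

\begin{theorem}
  \label{thm:path}
  Suppose that there is a path of degree $n\neq0$ along which
  $E<c$. Then there is a spherically symmetric path from $\mathsf v_0$
  to $\mathsf v_1$ along which $E<c$.
\end{theorem}

\noindent Its proof only uses that $V$ is convex, continuous and
non-negative, with $V(1)=0$.

\subsection{The amplitude of a connection on the sphere}
\label{sec:amplitude}

Let now $A$ be a smooth $\im\HH$-valued one-form on the unit sphere
$\Sph^2$. All integrals over $\Sph^2$ are taken with respect to the
uniform {\em probability} measure. We write $f\cdot g$ for the
pointwise Euclidean inner product, and $\la f,g\ra=\int f\cdot g$ and
$\|f\|$ for the $L^2$ inner product and norm.

The operator $L:=D^*D$ on $L^2(\Sph^2;\HH)$ commutes with right
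multiplication by quaternions. We denote its eigenvalues, counted with
their multiplicity over $\HH$, by $\lambda_1\leq\lambda_2\leq\dots$,
and we let $u$ be a ground state with $\|u\|=1$. For the restriction
of \eqref{eq:ansatz} to a sphere on which $|\psi|\leq1$, one has
$\lambda_{1}=\frac12(1-|\psi|)^2$,
$\lambda_{2}=\frac12(1+|\psi|)^2$ and $|F|=\frac12(1-|\psi|^2)$. This
suggests using $\lambda_1$ to define a substitute of $|\psi|$ for a
general connection.

\begin{definition}
  \label{def:alpha}
  If $0<\lambda_1<\frac12$, let $k:=\sqrt{2\lambda_1}$, $K:=1-k$ and
  $\beta:=3\big|\int|u|^2\omega\big|^2$. The {\em amplitude} of $A$ is
  \begin{align}
    \label{eq:alpha}
    \alpha:=K+\frac{K^2}{4k}\,\beta .
  \end{align}
  We set $\alpha:=1$ if $\lambda_1=0$, and $\alpha:=0$ if
  $\lambda_1\geq\frac12$.
\end{definition}

The second term in \eqref{eq:alpha} vanishes for symmetric
connections. It compensates for the motion of the center of mass of
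the ground state in part (iii) of the next statement.

\begin{proposition}
  \label{prop:sphere}
  The amplitude is a well defined, gauge invariant and continuous
  function of $A$. It lies in $(0,1)$ and depends smoothly on $A$ when
  $0<\lambda_1<\frac12$. Moreover:
  \begin{enumerate}[(i)]
  \item $\|F\|\geq\frac12(1-\alpha^2)$.
  \item $\lambda_1\geq\frac12(1-\alpha)^2$ and
    $\lambda_2\geq\frac12(1+\alpha)^2$.
  \item Let $A$ depend smoothly on a real parameter, and normalize the
    derivative of the ground state by $\int\bar u\dot u=0$. Where
    $0<\alpha<1$, we have
    \begin{align}
      \label{eq:kinetic}
      \dot\alpha^2+4\alpha^2\|\dot u\|^2\leq2\|\dot A\|^2 .
    \end{align}
    Where $\alpha=1$, we have $4\|\dot u\|^2\leq2\|\dot A\|^2$.
  \end{enumerate}
\end{proposition}

All of these are equalities for the symmetric connections with
$|\psi|\leq1$. They bound from below, in this order, the tangential
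curvature, the tangential derivatives of $\Phi$ and the radial
curvature by the corresponding terms of \eqref{eq:I}. Thus every
configuration and every choice of a center give rise to a symmetric
configuration of no larger energy.

This alone is not enough, because the angle between $\Phi$ and the
ground state lies in $[0,\frac\pi2]$, and all symmetric configurations
obtained in this way can be contracted to the same vacuum. However, at
a sphere on which the angle equals $\frac\pi2$ we may {\em unfold} it,
that is, continue it beyond $\frac\pi2$ at no cost in energy. Such
spheres are subject to four conditions and depend on five parameters:
the path parameter, the center and the radius. They form a family that
starts with a sphere of radius zero at a zero of $\Phi$ and ends at a
sphere with $\alpha=0$. The unfolded configurations along this family
will provide the path in Theorem \ref{thm:path}.

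\subsection{Outline of the paper}

Section \ref{sec:laplacian} collects integral identities for the
covariant Laplacian and proves parts (i) and (ii) of Proposition
\ref{prop:sphere}. Part (iii), which is the main computation, occupies
Section \ref{sec:kinetic}. In Section \ref{sec:competitors} we
construct the symmetric competitors, and in Section \ref{sec:pass} we
show that $\Bs$ is a positive critical value. Theorems \ref{thm:path}
and \ref{thm:main} are proved in Section \ref{sec:proof}. Within each
section, the statements come first and their proofs follow.

\section{The covariant Laplacian on the sphere}
\label{sec:laplacian}

In the lemmas of this section and the next, we assume that
$\lambda:=\lambda_1\in(0,\frac12)$. Besides $k=\sqrt{2\lambda}$ and
$K=1-k$, we use
\begin{align}
  \kappa:=1+K,\qquad \mu:=\frac{\kappa^2}{2}=\lambda+2K,\qquad
  t:=\frac\kappa k>1,\qquad \rho:=|u|^2,\qquad \sigma:=\rho-1 .
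\end{align}
For a function $f$ on $\Sph^2$, we denote by $f_\ell$ its component in
the spherical harmonics of degree $\ell$, on which $-\Delta$ acts as
$\Lambda_\ell:=\ell(\ell+1)$. In particular, $\beta=\|\sigma_1\|^2$. We
write $v\perp u$ if $\int\bar uv=0$ in $\HH$, and we let $P$ be the
orthogonal projection onto the set of such $v$.

The response of the spectrum to a change of $A$ is expressed by the
currents
\begin{align}
  j(f):=\im(Df\,\bar f),\qquad J(f):=\im(Du\,\bar f+Df\,\bar u).
\end{align}
Their $L^2$ norms can be computed in terms of gauge invariant
functions. To this end, for a smooth $v$ we set
\begin{align}
  m:=\bar uv,\qquad \Xi:=(L-\lambda)v,\qquad
  \mathcal W:=\|\nabla m\|^2-\la\nabla\rho,\nabla|v|^2\ra .
\end{align}

\begin{lemma}
  \label{lem:identities}
  For all smooth $f$ and $v$ we have
  \begin{align}
    \label{eq:quartic}
    \|j(f)\|^2+\tfrac34\big\|\nabla|f|^2\big\|^2=\la Lf,|f|^2f\ra
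  \end{align}
  and
  \begin{align}
    \mathcal W&=\int\Big(|v|^2|Du|^2+\rho|Dv|^2
                -2(Du\,\bar u)\cdot(Dv\,\bar v)\Big)\label{eq:W1}\\
              &=2\lambda\la\rho,|v|^2\ra+\la\Xi,\rho v\ra
                -\tfrac32\la\nabla\rho,\nabla|v|^2\ra
                -2\la j(u),j(v)\ra .\label{eq:W2}
  \end{align}
  If $v\perp u$, $\tau\in\R$ and $\phi:=u\cdot v+\tau\sigma$, then
  \begin{align}
    \label{eq:J}
    \|J(v+\tau u)\|^2=4\lambda\tau^2+\mathcal W-3\|\nabla\phi\|^2
    +4\lambda\|\phi\|^2+2\la\Xi\cdot u,\phi\ra .
  \end{align}
\end{lemma}

Next, we record that the density of the ground state is nearly
uniform.

\begin{lemma}
  \label{lem:ground}
  We have
  \begin{align}
    \label{eq:ground}
    \rho\leq\rho_*:=\frac1{1-k^2},\qquad
    \beta+4\|\sigma_2\|^2\leq\frac{k^2}2,\qquad \beta\leq3k^4 .
  \end{align}
\end{lemma}

From now on, let $v\perp u$ be smooth with $\|v\|=1$. We measure its
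failure to be an eigenfunction with eigenvalue $\mu$ by
\begin{align}
  \Theta:=(L-\mu)v=\Xi-2Kv,\qquad \eps:=\la\Theta,v\ra,\qquad
  z:=\|\Theta\|,
\end{align}
and we introduce the functions of mean zero
\begin{align}
  X:=\sqrt t\,\sigma,\qquad Y:=\frac{|v|^2-1}{\sqrt t},\qquad
  S:=X+Y,\qquad W:=\frac{2K}\kappa X_1 .
\end{align}
They enter through the quadratic expressions
\begin{align}
  \mathcal P&:=\sum_{\ell\geq1}\Big[\big(\tfrac34\Lambda_\ell-\mu\big)
              \|S_\ell\|^2+2K\la S_\ell,X_\ell\ra\Big],\\
  \mathcal Q&:=\sum_{\ell\geq2}(\Lambda_\ell-2)
              \la X_\ell,S_\ell-X_\ell\ra,\\
  \mathcal D&:=\|S_1-W\|^2-\sum_{\ell\text{ even}}
              \Big\|S_\ell-\frac2\kappa X_\ell\Big\|^2 .
\end{align}
Since $m$ has mean zero, its deficit in the Poincar\'e inequality
satisfies
\begin{align}
  \label{eq:deficit}
  \mathcal E:=\|\nabla m\|^2-2\|m\|^2\geq4\sum_{\ell\geq2}\|m_\ell\|^2 .
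\end{align}
With this notation, $\mathcal W$ can be bounded from both sides.

\begin{lemma}
  \label{lem:twosided}
  We have $\mathcal E\geq t\,\mathcal D$ and
  \begin{align}
    \label{eq:twosided}
    \mathcal E-\mathcal Q=\mathcal W-2\leq\frac2\kappa\,\eps
    +\frac1{\sqrt t}\la\Theta,Sv\ra-\mathcal P .
  \end{align}
\end{lemma}

Comparing the two sides on a second eigenfunction yields the spectral
gap, together with a remainder that we will need later.

\begin{lemma}
  \label{lem:gap}
  Let $\mathcal R:=\frac78\|W\|^2+3K\|X_2\|^2$, which depends only on
  $u$. Then $\lambda_2\geq\mu+\frac\kappa2\mathcal R$. In particular,
  every $v$ as above satisfies $\frac2\kappa\eps\geq\mathcal R\geq0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:identities}]
  We have $Df\,\bar f=\frac12\nabla|f|^2+j(f)$, and hence
  $|f|^2|Df|^2=\frac14|\nabla|f|^2|^2+|j(f)|^2$. This gives
  \eqref{eq:quartic}, because for real $\varphi$ an integration by
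  parts shows
  \begin{align}
    \label{eq:parts}
    \la Lf,\varphi f\ra=\int\varphi|Df|^2
    +\tfrac12\la\nabla\varphi,\nabla|f|^2\ra .
  \end{align}
  From $\nabla m=\overline{Du}\,v+\bar u\,Dv$ we obtain
  \begin{align}
    |\nabla m|^2=|v|^2|Du|^2+\rho|Dv|^2
    +\tfrac12\nabla\rho\cdot\nabla|v|^2-2j(u)\cdot j(v).
  \end{align}
  This is \eqref{eq:W1}, and together with \eqref{eq:parts} it gives
  \eqref{eq:W2}.

  Now take $f=u+sv$ in \eqref{eq:quartic} and note that
  $j(f)=j(u)+sJ(v)+s^2j(v)$. The coefficients of $s^2$ yield
  \begin{multline}
    \|J(v)\|^2+2\la j(u),j(v)\ra+3\|\nabla(u\cdot v)\|^2
    +\tfrac32\la\nabla\rho,\nabla|v|^2\ra\\
    =4\lambda\|u\cdot v\|^2+2\lambda\la\rho,|v|^2\ra
    +2\la\Xi\cdot u,u\cdot v\ra+\la\Xi,\rho v\ra .
  \end{multline}
  By \eqref{eq:W2}, this is \eqref{eq:J} with $\tau=0$, and it holds
  for every smooth $v$. Replacing $v$ by $v+\tau u$ leaves
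  $\mathcal W$ and $\Xi$ unchanged and turns $u\cdot v$ into
  $\tau+\phi$. As $\phi$ and $\Xi\cdot u$ have mean zero,
  \eqref{eq:J} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ground}]
  By Kato's inequality \cite{hess80} we have
  $-\Delta|u|\leq\lambda|u|$. The Green function
  $-\log\frac{1-\omega\cdot\omega'}2$ of $\Sph^2$ is non-negative and
  has integral one. Therefore $\max|u|\leq\int|u|+\lambda\max|u|$, and
  so $\rho\leq(1-\lambda)^{-2}\leq\rho_*$.

  Identity \eqref{eq:quartic} with $f=u$ gives
  $\sum_{\ell\geq1}(\frac34\Lambda_\ell-\lambda)\|\sigma_\ell\|^2
  \leq\lambda$, which implies the second bound. Finally,
  \eqref{eq:parts} with $f=u$ and linear $\varphi$ gives
  $(1-\lambda)\int\rho\,\omega=-\int|Du|^2\omega$. Hence
  $|\int\rho\,\omega|\leq2\lambda=k^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:twosided}]
  The equality in \eqref{eq:twosided} follows from
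  $\|m\|^2=1+\la X,Y\ra$. For the inequality, we insert
  $-2\la j(u),j(v)\ra\leq t\|j(u)\|^2+t^{-1}\|j(v)\|^2$ into
  \eqref{eq:W2} and use \eqref{eq:quartic}. With
  $N:=t\rho+|v|^2=\frac2k+\sqrt t\,S$, the result is
  \begin{align}
    t\,\mathcal W\leq\lambda\|N\|^2-\tfrac34\|\nabla N\|^2
    +\la\Xi,Nv\ra .
  \end{align}
  We substitute $\Xi=2Kv+\Theta$ and expand. The constant terms add up
  to $2+4K/k=2t$, and the remaining ones give \eqref{eq:twosided}.

  The map $U:=(|v|^2-\rho,2m)\in\R^5$ has mean zero and satisfies
  $|U|=|v|^2+\rho$. Since
  $\big||U(\omega)|-|U(-\omega)|\big|\leq|U(\omega)+U(-\omega)|$, the
  odd part of $|U|$ is bounded pointwise by the length of the even
  part of $U$. By \eqref{eq:deficit}, this gives
  \begin{align}
    \big\|(|v|^2+\rho)_1\big\|^2\leq
    \sum_{\ell\text{ even}}\big\|(|v|^2-\rho)_\ell\big\|^2+\mathcal E .
  \end{align}
  This is the claim $\mathcal E\geq t\,\mathcal D$, because
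  $(|v|^2+\rho)_1=\sqrt t\,(S_1-W)$ and
  $|v|^2-\rho=\sqrt t\,(S-\frac2\kappa X)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
  We first show that
  \begin{align}
    \label{eq:gapform}
    \mathcal P-\mathcal Q+\mathcal D-e\la S,Y\ra\geq\mathcal R
    \qquad\text{for all }e\in[0,Kk].
  \end{align}
  The contribution of $\ell=1$ to the left-hand side is
  \begin{align}
    \Big(\frac52-\mu-e\Big)\|S_1\|^2
    -\Big(k-\frac{e\kappa}{2K}\Big)\la S_1,W\ra+\|W\|^2 .
  \end{align}
  The first coefficient is at least $2(1-\frac K2)^2\geq2k^2$, and the
  second has modulus at most $k$. Hence this is at least
  $\frac78\|W\|^2$. For $\ell\geq2$ we discard the non-negative term
  $(\Lambda_\ell-6)(\frac34\|S_\ell\|^2-\la
  S_\ell,X_\ell\ra+\|X_\ell\|^2)$, and we subtract
  $\|S_\ell-\frac2\kappa X_\ell\|^2$ also for odd $\ell$. What remains
  is
  \begin{align}
    \Big(\frac72-\mu-e\Big)\|S_\ell\|^2
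    -\Big(\frac{2Kk}\kappa-e\Big)\la S_\ell,X_\ell\ra
    +\frac{4K(2+K)}{\kappa^2}\|X_\ell\|^2 .
  \end{align}
  Here the first coefficient is at least $\frac32$, and the second has
  modulus at most $2Kk/\kappa$. Since
  $4(2+K)-3\kappa^2=k(5+3K)\geq\frac23Kk^2$, this is at least
  $3K\|X_\ell\|^2$. Thus \eqref{eq:gapform} holds.

  Now let $Lv=\lambda_2v$, so that $\eps=\lambda_2-\mu$ and
  $\Theta=\eps v$. Since $\mathcal E\geq0$ and $t>1$, Lemma
  \ref{lem:twosided} gives $\mathcal E\geq\mathcal D$ and
  \begin{align}
    \label{eq:gapeps}
    \eps\Big(\frac2\kappa+\la S,Y\ra\Big)
    \geq\mathcal P-\mathcal Q+\mathcal D .
  \end{align}
  The bracket equals $t^{-1}\int(t\rho+|v|^2)|v|^2>0$. So
  \eqref{eq:gapform} with $e=0$ shows that $\eps\geq0$. If
  $\eps\leq Kk$, the claim follows from \eqref{eq:gapeps} and
  \eqref{eq:gapform} with $e=\eps$. If $\eps>Kk$, it follows from
  \begin{align}
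    \label{eq:Rvalue}
    \frac\kappa2\,\mathcal R=\frac{7K^2}{4k}\beta
    +\frac{3K\kappa^2}{2k}\|\sigma_2\|^2
    \leq\frac{7K}{4k}\big(\beta+4\|\sigma_2\|^2\big)\leq Kk,
  \end{align}
  where we used Lemma \ref{lem:ground}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sphere}, except for (iii)]
  If $\lambda_1=0$, then $A$ is gauge equivalent to zero and
  $\lambda_2=2$. If $\lambda_1\geq\frac12$, then (ii) is trivial. In
  the remaining case, Lemma \ref{lem:gap} shows that $u$ is unique up
  to right multiplication by a unit quaternion, so that $\alpha$ is
  well defined and smooth. By Lemma \ref{lem:ground} we have
  $0\leq\alpha-K\leq\frac18K^2k$. This gives $0<\alpha<1$, the
  continuity of $\alpha$ and the bound on $\lambda_1$. By
  \eqref{eq:Rvalue}, we also have
  $\lambda_2\geq\mu+7(\alpha-K)\geq\frac12(1+\alpha)^2$.

  For (i) we use a continuity argument of the kind introduced by
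  Uhlenbeck \cite{uhlenbeck82}, keeping track of the constants. Let
  \begin{align}
    \varsigma(A):=\sqrt2\,\min\big\{\|Dg\|:g\in H^1(\Sph^2;\Sph^3)\big\}.
  \end{align}
  This function is continuous with respect to $A\in L^2$, and
  $\sqrt{2\lambda_1}\leq\varsigma$. Let $A\in H^1$ and let $g$ be a
  minimizer. The form $\bar g\,Dg$ is coclosed, so it equals $*df$ for
  some $f\in H^1(\Sph^2;\im\HH)$ of mean zero. In an oriented
  orthonormal frame we have
  \begin{align}
    \label{eq:Hsystem}
    \Delta f+2\,\partial_1f\times\partial_2f=\bar gF_{12}\,g .
  \end{align}
  By the results of Wente \cite{wente69} (see also \cite{brezis84}),
  the function $f$ is bounded and satisfies the isoperimetric
  inequality
  $|\int f\cdot(\partial_1f\times\partial_2f)|\leq(\frac12\|\nabla
  f\|^2)^{3/2}$. We multiply \eqref{eq:Hsystem} by $f$ and use
  $2\|f\|^2\leq\|\nabla f\|^2=\frac12\varsigma^2$ to get
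  \begin{align}
    \label{eq:coulomb}
    \|F\|\geq\tfrac12\,\varsigma\,(2-\varsigma).
  \end{align}

  We may assume that $\|F\|<\frac12$. By a theorem of R{\aa}de
  \cite{rade92}, the Yang--Mills heat flow starting at $A$ exists for
  all times, is continuous in $H^1$, does not increase $\|F\|$, and
  converges in $H^1$ to a Yang--Mills connection. Such a connection on
  $\Sph^2$ reduces to $U(1)$ and has constant $|F|\in\frac12\Z$
  \cite{atiyah83}. Hence the limit is flat and has $\varsigma=0$. By
  \eqref{eq:coulomb}, the value $\varsigma=1$ is never taken along the
  flow, so $\varsigma(A)<1$. Therefore
  $k:=\sqrt{2\lambda_1}\leq\varsigma(A)<1$ and
  $\|F\|\geq\frac12k(2-k)\geq\frac12(1-\alpha^2)$.
\end{proof}

\section{The kinetic bound
  $\dot\alpha^2+4\alpha^2\|\dot u\|^2\leq2\|\dot A\|^2$}
\label{sec:kinetic}

We keep the notation of Section \ref{sec:laplacian}. By first order
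perturbation theory, the bound \eqref{eq:kinetic} is dual to an upper
bound for the current in \eqref{eq:J}. As
$3\Lambda_\ell-4\lambda\geq16$ for $\ell\geq2$, the components of
$\phi$ of degree at least two contribute at most
\begin{align}
  \label{eq:N}
  \mathcal N:=\frac1{16}\sum_{\ell\geq2}\|(\Xi\cdot u)_\ell\|^2
\end{align}
to the right-hand side of \eqref{eq:J}. We first control
$\mathcal W+\mathcal N$, with some room to spare.

\begin{lemma}
  \label{lem:key}
  For smooth $v\perp u$ with $\|v\|=1$ we have
  \begin{align}
    \label{eq:key}
    \mathcal W+\mathcal N+\frac32k\eps
    \leq\frac{4K^2+4K\eps+(1-k^2)z^2}{2\alpha^2}.
  \end{align}
\end{lemma}

The spare term $\frac32k\eps$ is used for the component of degree one,
by means of the following estimate.

\begin{lemma}
  \label{lem:zeta}
  For $v$ as above, the function $\zeta:=(\Theta\cdot u)_1$ satisfies
  $\|\zeta\|^2\leq3k\eps$.
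\end{lemma}

It is in this component that the correction in \eqref{eq:alpha}
matters. We write
\begin{align}
  \label{eq:delta}
  \alpha=K(1+\delta),\quad \delta:=\frac{K\beta}{4k}\leq\frac{Kk}8,
  \qquad\quad
  \frac{\partial\alpha}{\partial K}=1+\gamma,\quad
  \gamma:=\frac{K(1+k)\beta}{4k^2}\leq\frac18,
\end{align}
where the derivative is taken at fixed $\beta$ and the bounds come
from Lemma \ref{lem:ground}. The dual form of \eqref{eq:kinetic} then
reads as follows.

\begin{proposition}
  \label{prop:dual}
  For all smooth $v\perp u$ and all $\tau\in\R$ we have
  \begin{align}
    \label{eq:dual}
    \|J(v+\tau u)\|^2\leq\frac{2k^2\tau^2}{(1+\gamma)^2}
    +\frac1{2\alpha^2}
    \Big\|(L-\lambda)v-\frac{K^2\tau}{1+\gamma}P(\sigma_1u)\Big\|^2 .
  \end{align}
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:key}]
  Since $(1+\delta)^{-2}\geq1-2\delta$ and $\eps\geq0$, the right-hand
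  side of \eqref{eq:key} is at least
  \begin{align}
    2-\frac{K\beta}k+\Big(\frac2K-\frac k2\Big)\eps
    +\Big(1-\frac{Kk}4\Big)\frac{1+k}{2K}z^2 .
  \end{align}
  Moreover, $(1+k)^{-2}\leq1-\frac32Kk$ and $Kk\leq\frac14$ imply
  $\frac{Kk}4+\frac2{13(1+k)^2}\leq\frac16$. It therefore suffices to
  prove
  \begin{align}
    \label{eq:goal}
    \mathcal W-2+\mathcal N-\frac{\rho_*}{13}z^2+\frac{K\beta}k
    \leq\Big(\frac2K-2k\Big)\eps+\frac{5(1+k)}{12K}z^2 .
  \end{align}
  We distinguish two cases according to the size of
  $\|Dv\|^2=\mu+\eps$.

  \medskip
  \textit{Step 1: The case $\mu+\eps\geq\frac{15}4$.}\\
  Let $T:=\|Lv\|$, so that $1\leq T\leq\mu+z$. Kato's inequality gives
  $|v|\leq(T-\Delta)^{-1}|(L+T)v|$. If $c>0$ solves $c^2+c=T^2$, then
  $(\Lambda_\ell+T)^2\geq(\ell^2+c)((\ell+1)^2+c)$. The
  Cauchy--Schwarz inequality and a telescoping sum thus yield
  \begin{align}
    \max|v|^2\leq4T^2\sum_{\ell\geq0}\frac{2\ell+1}{(\Lambda_\ell+T)^2}
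    \leq\frac{4T^2}c\leq4T+\frac52 .
  \end{align}
  By \eqref{eq:W1} we have
  $\mathcal W\leq(1+k)\rho_*(\mu+\eps)+(1+k^{-1})\lambda\max|v|^2$,
  and hence
  \begin{align}
    K\mathcal W\leq\mu+\eps+Kk(1+k)\Big(\kappa^2+\frac54+2z\Big).
  \end{align}
  We also have $\mathcal N\leq\frac{\rho_*}{16}(4K^2+4K\eps+z^2)$. We
  multiply \eqref{eq:goal} by $K$ and use $K\rho_*\leq1$,
  $\beta\leq\frac12k^2$ and $Kk\leq\frac14$. It then remains to check
  that
  \begin{align}
    \label{eq:large}
    \frac{k^2}2+\frac{K^2(1+2k)}4+k(1-k^2)\Big(\kappa^2+\frac54\Big)
    \leq\frac\eps4+(1+k)\Big(\frac5{12}z^2-\frac z2\Big).
  \end{align}
  Since $K^2(1+2k)\leq1$ and $\kappa^2\leq4-3k$, the left-hand side is
  at most $\frac14+\frac{21}4k-\frac52k^2$. Since
  $z\geq\eps\geq\frac74+\frac32k$, the right-hand side is at least
  $\frac56+\frac{11}5k+2k^2$. The difference
  $\frac7{12}-\frac{61}{20}k+\frac92k^2$ has negative discriminant,
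  which proves \eqref{eq:large}.

  \medskip
  \textit{Step 2: The case $\mu+\eps\leq\frac{15}4$. Reduction to a
    quadratic form.}\\
  As $\Xi\cdot u=2K\re m+\Theta\cdot u$, the bound \eqref{eq:deficit}
  gives
  \begin{align}
    \mathcal N\leq\frac1{16}\big(K\sqrt{\mathcal E}+\sqrt{\rho_*}\,z\big)^2
    \leq\frac{K^2}3\mathcal E+\frac{\rho_*}{13}z^2 .
  \end{align}
  We write
  $\mathcal W-2=\frac32(\mathcal W-2)-\frac12(\mathcal E-\mathcal Q)$
  and apply \eqref{eq:twosided} to the first term. Since
  $K/t\leq\frac14(1-K^2)$, Lemma \ref{lem:twosided} also gives
  $(\frac12-\frac{K^2}3)\mathcal E\geq\frac{3K}{2t}\mathcal
  E\geq\frac32K\mathcal D$. Finally, we note that
  \begin{align}
    \frac{K\beta}k=\frac\kappa{4K}\|W\|^2,\qquad
    \frac2K-2k-\frac3\kappa=\frac3\kappa G,\qquad
    G:=\frac{2(1+K^3)}{3K}-1>0,
  \end{align}
  and that $\frac2\kappa\eps\geq\mathcal R$ by Lemma
  \ref{lem:gap}. Altogether, \eqref{eq:goal} follows from
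  \begin{align}
    \label{eq:goal2}
    \frac1{\sqrt t}\la\Theta,Sv\ra\leq\mathcal A+\frac{5(1+k)}{18K}z^2,
    \qquad
    \mathcal A:=\mathcal P-\frac13\mathcal Q+K\mathcal D+G\mathcal R
    -\frac\kappa{6K}\|W\|^2 .
  \end{align}

  \textit{Step 3: Coercivity of $\mathcal A$.}\\
  We claim that $\mathcal A\geq\sum_{\ell\geq1}a_\ell\|S_\ell\|^2$,
  where
  \begin{align}
    \label{eq:al}
    a_1:=1-\frac{K^2}2-\frac{5k^2}8,\qquad a_2:=\min\{2,4k\},\qquad
    a_\ell:=\frac59\Lambda_\ell\quad(\ell\geq3).
  \end{align}
  The contribution of $\ell=1$ to $\mathcal A$ is
  \begin{align}
    \Big(1-\frac{K^2}2\Big)\|S_1\|^2+k\la S_1,W\ra
    +\Big(K+\frac{7K^2}{12}+\frac5{12K}-\frac{25}{24}\Big)\|W\|^2 .
  \end{align}
  By $K^2\geq K-\frac14$ and the arithmetic--geometric mean
  inequality, the last coefficient is at least
  $\frac{\sqrt{95}}6-\frac{19}{16}>\frac25$. Minimizing over $W$ gives
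  $a_1$.

  The contribution of $\ell=2$ is
  $(4-2K-\frac{K^2}2)\|S_2\|^2+b\la S_2,X_2\ra+c\|X_2\|^2$ with
  \begin{align}
    b=2K+\frac{4K}\kappa-\frac43,\qquad
    c=\frac43-\frac{4K}{\kappa^2}+3KG\geq\frac73-3K+2K^3 .
  \end{align}
  For $K\leq\frac12$ we have $|b|\leq\frac43$ and $c\geq\frac56$, and
  minimizing over $X_2$ leaves a coefficient of at least
  $\frac{23}8-\frac8{15}>2$. For $K\geq\frac12$ we have
  $0\leq b\leq\frac83K$, because $4K/\kappa\leq\kappa$. We also have
  $c\geq\frac{32}{27}K$, because
  $2K^3+\frac76+\frac76\geq3(\frac{49}{18})^{1/3}K\geq\frac{113}{27}K$.
  Hence $\frac{b^2}{4c}\leq\frac32K\leq2K-\frac{K^2}2$, which leaves
  at least $4k$.

  For $\ell\geq3$ let $y:=\frac13(\Lambda_\ell-2)$. The coefficients
  of $\|S_\ell\|^2$, $-\la S_\ell,X_\ell\ra$ and $\|X_\ell\|^2$ are
  \begin{align*}
    \tfrac34\Lambda_\ell-\mu,&&y-2K,&&y
    &&&\text{for odd }\ell,\\
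    \tfrac34\Lambda_\ell-\mu-K,&&y-2K-\tfrac{4K}\kappa,
                                    &&y-\tfrac{4K}{\kappa^2}
    &&&\text{for even }\ell .
  \end{align*}
  In both cases the second number lies between zero and the third, so
  minimizing over $X_\ell$ costs at most a quarter of the second. What
  is left is at least $\frac23\Lambda_\ell-\frac43$ for odd $\ell$,
  where $\Lambda_\ell\geq12$, and at least
  $\frac23\Lambda_\ell-\frac{11}6$ for even $\ell$, where
  $\Lambda_\ell\geq20$. This proves the claim.

  \medskip
  \textit{Step 4: Conclusion.}\\
  The isoperimetric inequality on $\Sph^2$ implies
  $\|f-\int f\|\leq\int|\nabla f|$. With $f=|v|^2$ we get
  $\int|v|^4\leq1+4\|Dv\|^2\leq16$. Let $\Gamma$ be the operator
  $f\mapsto\sum_{\ell\geq3}f_\ell/a_\ell$. Its kernel satisfies
  \begin{align}
    \int\Gamma(\omega,\cdot)^2
    =\frac{81}{25}\sum_{\ell\geq3}\frac{2\ell+1}{\Lambda_\ell^2}
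    =\frac9{25}\qquad\text{for every }\omega\in\Sph^2 .
  \end{align}
  The Hilbert--Schmidt norm of $|v|\,\Gamma\,|v|$ is therefore at most
  $\frac35(\int|v|^4)^{1/2}\leq\frac{12}5$, which means that
  $\|\sum_{\ell\geq3}S_\ell\,v\|^2
  \leq\frac{12}5\sum_{\ell\geq3}a_\ell\|S_\ell\|^2$. For $\ell=1,2$ we
  use $\max S_\ell^2\leq(2\ell+1)\|S_\ell\|^2$. The triangle and
  Cauchy--Schwarz inequalities now give
  \begin{align}
    \|Sv\|^2\leq C_K\,\mathcal A,\qquad
    C_K:=\frac3{a_1}+\frac5{a_2}+\frac{12}5 .
  \end{align}
  Thus the left-hand side of \eqref{eq:goal2} is at most
  $\mathcal A+\frac{C_K}{4t}z^2$, and it remains to verify
  \begin{align}
    \label{eq:final}
    C_K\leq\frac{10}9\Big(1+\frac2K+\frac2k\Big).
  \end{align}
  The function $a_1$ is concave in $K$. At
  $K=0,\frac14,\frac12,\frac45,1$ it takes the values
  $\frac38,\frac{79}{128},\frac{23}{32},\frac{131}{200},\frac12$. This
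  gives the following bounds:
  \[
    \renewcommand{\arraystretch}{1.4}
    \begin{array}{c|c|c}
      K & \text{upper bound for }C_K
      & \text{lower bound for the right-hand side}\\ \hline
      (0,\frac14] & 12.9 & 12.96\\
      {}[\frac14,\frac12] & 9.9 & 10\\
      {}[\frac12,\frac45] & 7+\frac5{4k} & 7.2+\frac5{4k}\\
      {}[\frac45,1) & 8.4+\frac5{4k} & 8.75+\frac5{4k}
    \end{array}
  \]
  In the last two rows we used that
  $\frac{10}9+\frac{20}{9K}+\frac{35}{36k}$ has the minimum
  $\frac{10}9+(\sqrt{20/9}+\sqrt{35/36})^2>7.2$ and is increasing for
  $K\geq\frac45$. This proves \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zeta}]
  Let $f$ be a real spherical harmonic of degree one with
  $\|f\|=1$. Then $|\nabla f|^2=3-f^2$, and $f^2-1$ is a harmonic of
  degree two with norm $2/\sqrt5$. By Lemma \ref{lem:ground} we have
  $\int\rho f^2\geq1-k/\sqrt{10}$. Consequently,
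  \begin{align}
    \begin{split}
      \la(L-\mu)P(fu),P(fu)\ra
      &=\int\rho|\nabla f|^2-2K\Big(\int\rho f^2-\la\sigma,f\ra^2\Big)\\
      &\leq k\Big(2+\frac{1+2K}{\sqrt{10}}+Kk\Big)\leq3k .
    \end{split}
  \end{align}
  By Lemma \ref{lem:gap}, the quadratic form of $L-\mu$ is
  non-negative on the range of $P$. The Cauchy--Schwarz inequality for
  this form gives $\la\Theta,fu\ra^2\leq3k\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
  By homogeneity and continuity we may assume that $\|v\|=1$. Let
  \begin{align}
    \xi:=\tau\sigma_1,\qquad c:=\frac{K^2}{1+\gamma},\qquad
    p:=\frac c{\alpha^2}=\frac1{(1+\gamma)(1+\delta)^2}.
  \end{align}
  We have $\la v,P(\xi u)\ra=\la\xi,\phi_1-\xi\ra$. We also have
  $\la\Theta,P(\xi u)\ra=\la\xi,\zeta\ra$, which is at most
  $K\la\xi,\zeta\ra+kz\|P(\xi u)\|$. Expanding the square, we obtain
  \begin{align}
    \|\Xi-cP(\xi u)\|^2\geq4K^2+4K\eps+(1-k^2)z^2
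    -4Kc\la\xi,\phi_1-\xi\ra-2Kc\la\xi,\zeta\ra .
  \end{align}
  Moreover, the definition of $\gamma$ gives
  \begin{align}
    4\lambda\tau^2-\frac{2k^2\tau^2}{(1+\gamma)^2}
    =\frac{K(1+k)(1+\frac\gamma2)}{(1+\gamma)^2}\|\xi\|^2 .
  \end{align}
  We combine these two relations with \eqref{eq:J}, \eqref{eq:N} and
  Lemmas \ref{lem:key} and \ref{lem:zeta}. This shows that the
  right-hand side of \eqref{eq:dual} exceeds the left-hand side by at
  least
  \begin{align}
    \label{eq:mode1}
    (4-2K^2)\|\phi_1\|^2+(4-2p)\la\phi_1,K\xi\ra+q\|K\xi\|^2
    -\la2\phi_1+pK\xi,\zeta\ra+\tfrac12\|\zeta\|^2,
  \end{align}
  where
  \begin{align}
    q:=\frac1{K(1+\gamma)}\left(\frac2{(1+\delta)^2}
    -(1+k)\frac{1+\frac\gamma2}{1+\gamma}\right).
  \end{align}
  The minimum of \eqref{eq:mode1} over $\zeta$ is
  \begin{align}
    \label{eq:mode1b}
    2(1-K^2)\|\phi_1\|^2+4(1-p)\la\phi_1,K\xi\ra
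    +\Big(q-\frac{p^2}2\Big)\|K\xi\|^2 .
  \end{align}

  It remains to see that this form is non-negative. By
  \eqref{eq:delta} we have
  $(1+\frac\gamma2)/(1+\gamma)\leq1-\frac49\gamma$ and
  $(1+k)\gamma\geq K\beta/k=4\delta$. Hence
  \begin{align}
    q\geq\frac1{1+\gamma}\Big(1-\frac{5\beta}{9k}\Big)
    \geq\frac{13}{18(1+\gamma)},\qquad
    q-\frac{p^2}2\geq\frac{13}{18(1+\gamma)}-\frac1{2(1+\gamma)^2}
    \geq\frac29 .
  \end{align}
  On the other hand,
  \begin{align}
    0\leq1-p\leq\gamma+2\delta=\frac{K(1+3k)\beta}{4k^2}
    \leq\frac\beta{3k^2},
  \end{align}
  and Lemma \ref{lem:ground} gives
  $\beta^2/k^4\leq\min\{\frac14,9k^4\}\leq k$. Therefore
  $16(1-p)^2\leq\frac{16}9k\leq8(1-K^2)(q-\frac{p^2}2)$, and
  \eqref{eq:mode1b} is non-negative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sphere} (iii)]
  Differentiating $\la Du,Df\ra$ with respect to the connection gives
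  $\la\dot Lu,f\ra=\la\dot A,J(f)\ra$. We pair the equation
  $\dot Lu+(L-\lambda)\dot u=\dot\lambda u$ with $v+\tau u$, where
  $v\perp u$, and obtain
  \begin{align}
    \label{eq:perturb}
    \tau\dot\lambda-\la(L-\lambda)v,\dot u\ra=\la\dot A,J(v+\tau u)\ra .
  \end{align}
  Let $0<\alpha<1$. Then $\dot\lambda=-k\dot K$ and
  $\dot\beta=4\la\sigma_1u,\dot u\ra$, so that
  $\dot\alpha=(1+\gamma)\dot K+\frac{K^2}k\la\sigma_1u,\dot u\ra$. We
  choose $\tau$ and $v$ by
  \begin{align}
    \tau=-\frac{(1+\gamma)\dot\alpha}k,\qquad
    (L-\lambda)v=\frac{K^2\tau}{1+\gamma}P(\sigma_1u)-4\alpha^2\dot u .
  \end{align}
  The left-hand side of \eqref{eq:perturb} then equals
  $T:=\dot\alpha^2+4\alpha^2\|\dot u\|^2$, while the right-hand side
  of \eqref{eq:dual} equals $2T$. Thus $T\leq\|\dot A\|\sqrt{2T}$,
  which is \eqref{eq:kinetic}.

  If $\alpha=1$, we may assume that $A=0$ and $u=1$. Then
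  $\|J(v)\|^2\leq\|\nabla v\|^2\leq\frac12\|Lv\|^2$, and
  \eqref{eq:perturb} with $\tau=0$ and $Lv=-\dot u$ gives the claim.
\end{proof}

\section{Building symmetric competitors}
\label{sec:competitors}

We describe symmetric configurations by the gauge invariant quantities
$\alpha=|\psi|$ and $h=|H|$, together with an angle $\theta$ that
measures their relative phase. Given such a triple, we set
\begin{align}
  w:=\frac{2\alpha^2}{2\alpha^2+r^2h^2},\qquad
  e_{\mathrm{kin}}:=\frac12\alpha'^2+r^2h'^2+r^2h^2w\,\theta'^2,
\end{align}
and
\begin{align}
  \label{eq:Ihat}
  \widehat I(\alpha,h,\theta):=4\pi\int_0^\infty\left(e_{\mathrm{kin}}
  +\frac{(1-\alpha^2)^2}{4r^2}
  +h^2\Big(\frac{(1-\alpha)^2}2+2\alpha\sin^2\theta\Big)
  +r^2V(h^2)\right)\intd r .
\end{align}
The angle is only defined where $\alpha>0$, and all terms that contain
it are understood to vanish elsewhere.

\begin{definition}
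  \label{def:triple}
  A triple $(\alpha,h,\theta)$ is {\em admissible}, with constants $C$
  and $R$, if the following holds:
  \begin{enumerate}[1)]
  \item $\alpha$ and $h$ are Lipschitz on $[0,\infty)$, with
    $0\leq\alpha\leq1$, $\alpha(0)=1$ and $h(r)>0$ for $r>0$;
  \item $\theta:\{r>0:\alpha(r)>0\}\to[-\pi,\pi]$ is locally
    Lipschitz, and $h\sin\theta\to0$ as $r\to0$;
  \item $e_{\mathrm{kin}}\leq Cr^2$ almost everywhere;
  \item $\alpha=h=1$ and $\sin\theta=0$ for $r\geq R$.
  \end{enumerate}
  Admissible triples with common constants {\em converge} to an
  admissible triple $(\alpha,h,\theta)$ if the first two components
  converge uniformly and the angles converge pointwise on the domain
  of $\theta$.
\end{definition}

To an admissible triple we associate the profiles
\begin{align}
  \label{eq:reconstruct}
  \vartheta(r):=w(r)\theta(r)-\int_0^r\theta\,w',\qquad
  \psi:=\alpha e^{2i(\vartheta-\theta)},\qquad H:=he^{i\vartheta}.
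\end{align}
We let $\mathsf C(\alpha,h,\theta)$ be the configuration
\eqref{eq:ansatz} with these profiles, followed by the gauge
transformation \eqref{eq:gauge} with the value $\vartheta(R)$.

\begin{lemma}
  \label{lem:reconstruct}
  The configuration $\mathsf C(\alpha,h,\theta)$ is spherically
  symmetric and Lipschitz, equals $(0,1)$ outside of a ball, and has
  energy $\widehat I(\alpha,h,\theta)$. Along a convergent sequence of
  triples, these configurations converge uniformly, with uniformly
  bounded Lipschitz constants and supports. If $\alpha(r_0)=0$, then
  $\mathsf C(\alpha,h,\theta)$ does not change when $\pi$ is
  subtracted from $\theta$ on $(r_0,\infty)$.
\end{lemma}

Triples whose angle stays within $\frac\pi2$ of a multiple of $\pi$
can be brought to a vacuum without crossing a barrier.

\begin{lemma}
  \label{lem:contract}
  Let $\nu\in\{0,1\}$, and let $(\alpha,h,\theta)$ be admissible with
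  $|\theta-\nu\pi|\leq\frac\pi2$. Then it can be joined to
  $(1,1,\nu\pi)$ by a continuous family of admissible triples along
  which $\widehat I$ does not increase. Moreover,
  $\mathsf C(1,1,\nu\pi)=\mathsf v_\nu$.
\end{lemma}

We now extract a triple from a general configuration. Let $(A,\Phi)$
be smooth and equal to $(0,1)$ outside of a ball, and assume that
$\Phi$ has finitely many zeros. Given $y\in\R^3$ and $r\geq0$, we pull
the fields back to $\Sph^2$ by $\omega\mapsto y+r\omega$ and call the
result $(A^r,\Phi^r)$. Let $\alpha(r)$ be the amplitude of $A^r$ and
let $h(r):=\|\Phi^r\|$. Where $\alpha>0$, we denote by $\Pi$ the
orthogonal projection onto the ground state line $u\HH$, and for $r>0$
we define
\begin{align}
  \chi(r):=\arccos\frac{\|\Pi\Phi^r\|}{\|\Phi^r\|}
  \in\Big[0,\frac\pi2\Big].
\end{align}

\begin{proposition}
  \label{prop:symmetrize}
  The triple $(\alpha,h,\chi)$ is admissible, with constants that
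  depend only on bounds for $|y|$, $|F|$, $|D\Phi|$ and the support of
  $(A,\Phi-1)$. It satisfies
  \begin{align}
    \widehat I(\alpha,h,\chi)\leq E(A,\Phi).
  \end{align}
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:reconstruct}]
  The denominator of $w$ is positive on $[0,\infty)$, so $\sqrt w$ is
  Lipschitz, and $w(0)=1$. The functions $w\theta$ and $\psi$ are
  continuous for $r>0$ and vanish where $\alpha=0$. On the open set
  $\{r>0:\alpha>0\}$ we have $\vartheta'=w\theta'$, and thus
  \begin{align}
    \label{eq:kinid}
    \frac12|\psi'|^2+r^2|H'|^2=\frac12\alpha'^2+r^2h'^2
    +\big(2\alpha^2(1-w)^2+r^2h^2w^2\big)\theta'^2=e_{\mathrm{kin}} .
  \end{align}
  It follows that $\vartheta$, $\psi$ and $H$ are locally Lipschitz
  for $r>0$. Almost everywhere on $\{\alpha=0\}$ we have
  $\psi'=\vartheta'=0$, so \eqref{eq:kinid} holds there as well. Since
  $|H-\psi\bar H|=h|1-\alpha e^{-2i\theta}|$, we get
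  $I(\psi,H)=\widehat I(\alpha,h,\theta)$.

  As $r\to0$ we have $\vartheta-\theta\to0$, and hence $\psi\to1$ and
  $\im H\to0$. Together with \eqref{eq:kinid}, this shows that
  $|\psi'|/r$, $|\psi-1|/r^2$, $|H'|$ and $|\im H|/r$ are bounded in
  terms of $C$. So the fields \eqref{eq:ansatz} are Lipschitz on
  $\R^3$. For $r\geq R$ the function $\vartheta$ is constant and
  $(\psi,H)=(e^{2i\vartheta},e^{i\vartheta})$.

  Along a convergent sequence, the functions $\sqrt w\,\theta$
  converge pointwise and boundedly, while $(\sqrt w)'$ converges
  weakly-$*$ in $L^\infty(0,R)$. As
  $\theta w'=2\sqrt w\,\theta\,(\sqrt w)'$, the functions $\vartheta$,
  $\psi$ and $H$ converge pointwise for $r>0$. In particular, the
  numbers $\vartheta(R)$ converge. The uniform Lipschitz bounds then
  give uniform convergence of the configurations. The last assertion
  follows from \eqref{eq:reconstruct} and $w(r_0)=0$.
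\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
  We move $\theta$ linearly to $\nu\pi$, then $\alpha$ linearly to
  $1$, and finally $h$ linearly to $1$. None of the terms in
  \eqref{eq:Ihat} increases during these steps. For the last triple we
  have $\vartheta\equiv\nu\pi$, which gives $\mathsf v_\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:symmetrize}]
  All quantities are gauge invariant, so we may work in the radial
  gauge centered at $y$. With dots denoting derivatives in $r$, and
  with $F^r$ the curvature of $A^r$, we have
  \begin{align}
    \label{eq:slicing}
    E=4\pi\int_0^\infty\left(\|\dot A^r\|^2+r^2\|\dot\Phi^r\|^2
    +\frac{\|F^r\|^2}{r^2}+\|D\Phi^r\|^2
    +r^2\int V(|\Phi^r|^2)\right)\intd r .
  \end{align}
  By Proposition \ref{prop:sphere} (i) and (ii) and by Jensen's
  inequality, the last three terms dominate the last three terms of
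  \eqref{eq:Ihat}. For the middle one we use
  \begin{align}
    \|D\Phi^r\|^2\geq h^2(\lambda_1\cos^2\chi+\lambda_2\sin^2\chi)
    \geq h^2\Big(\frac{(1-\alpha)^2}2+2\alpha\sin^2\chi\Big).
  \end{align}

  The first two terms in \eqref{eq:slicing} are bounded by $Cr^2$. The
  function $\alpha$ is continuous, and by \eqref{eq:kinetic} it has a
  bounded derivative on the open set $\{0<\alpha<1\}$. Hence it is
  Lipschitz, and $\alpha'=0$ almost everywhere outside of this
  set. Let $\widehat\Phi:=\Phi^r/h$, so that
  $\|\dot\Phi^r\|^2=h'^2+h^2\|\partial_r\widehat\Phi\|^2$. The angle
  $\chi$ is the distance between the lines $u\HH$ and
  $\widehat\Phi\HH$ in the quotient of the unit sphere of $L^2$ by the
  unit quaternions. By the triangle inequality, it is locally
  Lipschitz with $|\chi'|\leq\|\dot u\|+\|\partial_r\widehat\Phi\|$. The
  Cauchy--Schwarz inequality gives
  \begin{align}
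    r^2h^2w\,\chi'^2\leq2\alpha^2\|\dot u\|^2
    +r^2h^2\|\partial_r\widehat\Phi\|^2 .
  \end{align}
  By Proposition \ref{prop:sphere} (iii), we conclude that
  $e_{\mathrm{kin}}\leq\|\dot A^r\|^2+r^2\|\dot\Phi^r\|^2$ almost
  everywhere.

  Finally, for $r=0$ and for large $r$ the field $\Phi^r$ is parallel
  and $A^r$ is flat. This gives the remaining conditions in Definition
  \ref{def:triple}.
\end{proof}

\section{The symmetric mountain pass}
\label{sec:pass}

Before turning to general paths, we show that the symmetric barrier is
a critical value. The only issue is a possible loss of energy at
infinity, which we exclude by first solving the problem on finite
intervals.

\begin{proposition}
  \label{prop:pass}
  We have $\Bs>0$, and there is a spherically symmetric solution of
  the Euler--Lagrange equations of \eqref{eq:E}, smooth up to a gauge
  transformation, with energy $\Bs$.
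\end{proposition}

\begin{proof}
  \textit{Step 1: Finite intervals.}\\
  For $R\geq2$ we consider the complete Hilbert manifold
  \begin{align}
    \mathcal X_R:=\big\{(\psi,H):\ \psi',\,rH'\in L^2(0,R),\
    \psi(0)=1,\ |H(R)|=1,\ \psi(R)=H(R)^2\big\},
  \end{align}
  whose elements we extend by constants to $r>R$. They satisfy
  \begin{align}
    \label{eq:apriori}
    |\psi(r)-1|\leq C\sqrt{r\,I(\psi,H)},\qquad
    |H(r)-H(R)|\leq C\sqrt{I(\psi,H)/r}.
  \end{align}
  Let $b_R$ be the infimum of $\max I$ over continuous paths in
  $\mathcal X_R$ from $(1,1)$ to $(1,-1)$. If $I\leq1$, then
  \eqref{eq:apriori} and the term $\int_1^2|H-\psi\bar H|^2$ give
  $|\im H(R)|\leq C\sqrt I$. Every path meets $H(R)=\pm i$, so $b_R$
  is bounded below by a positive constant independent of $R$.

  In the radial gauge, a symmetric path of odd degree becomes a path
  of the above kind for all large $R$. Conversely, given a path in
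  $\mathcal X_R$, we apply \eqref{eq:gauge} with a continuous lift
  $\vartheta$ of $\arg H(R)$. By Hardy's inequality, the result is an
  $H^1$-continuous family of symmetric configurations that joins
  $\mathsf v_0$ to a smooth vacuum of odd degree. It can be
  approximated by smooth symmetric paths. Hence $b_R\to\Bs$ as
  $R\to\infty$, and in particular $\Bs>0$.

  By Hardy's inequality and \eqref{eq:apriori}, the functional $I$ on
  $\mathcal X_R$ is the sum of
  \begin{align}
    \label{eq:leading}
    4\pi\int_0^R\Big(\frac12|\psi'|^2+\frac{(\re\psi-1)^2}{r^2}
    +r^2|H'|^2+2(\im H)^2\Big)\intd r
  \end{align}
  and a smooth functional whose differential maps weakly convergent
  sequences to strongly convergent ones. Its sublevel sets are
  bounded, so it satisfies the Palais--Smale condition. The minimax
  principle \cite{palais66} provides a critical point $(\psi,H)$ with
  $I(\psi,H)=b_R$. Variations of the form $(2if\psi,ifH)$ with real
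  $f$ and $f(0)=0$ show that
  \begin{align}
    \label{eq:gauss}
    \im(\bar\psi\psi')+r^2\im(\bar HH')=0 .
  \end{align}

  \textit{Step 2: The limit $R\to\infty$.}\\
  All constants below are independent of $R$. By \eqref{eq:apriori}
  there is $T_0$ such that $H=he^{i\vartheta}$ with $h\geq\frac12$ and
  $|h-1|\leq Cr^{-1/2}$ for $r\geq T_0$. The function
  $\zeta:=\psi-e^{2i\vartheta}$ is bounded in $H^1(T_0,\infty)$, and
  on $(T_0,R)$ we have
  \begin{align}
    \psi''&=h^2\zeta+r^{-2}(|\psi|^2-1)\psi,\\
    (r^2h')'&=\tfrac12h|\zeta|^2+r^2h\vartheta'^2+r^2hV'(h^2).
  \end{align}
  For large $T$, let $\eta$ increase from $0$ to $1$ on $[T,T^2]$ with
  $\eta'=1/(r\log T)$, and let it be constant elsewhere. We multiply
  the two equations by $\eta\bar\zeta$ and by $\eta(h-1)$, both of
  which vanish at $R$. We use Hardy's inequality
  $\int(h-1)^2\leq4\int r^2h'^2$ and the bound
  $h(h-1)V'(h^2)\geq\frac23V(h^2)$ to obtain
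  \begin{align}
    \int_{T^2}^\infty\Big(|\psi'|^2+h^2|\zeta|^2+r^2h'^2
    +r^2V(h^2)\Big)\intd r\leq\frac C{\log T}.
  \end{align}
  The two remaining terms of $I$ have integral at most $C/T$ over
  $(T,\infty)$, by \eqref{eq:gauss} and the boundedness of $\psi$.

  On bounded intervals, a subsequence of the critical points converges
  weakly as $R\to\infty$. We test the equations with a cutoff of the
  difference to the limit and use the decomposition
  \eqref{eq:leading}. This shows that the convergence is locally
  strong. As the tails are uniformly small, the limit has energy
  $\Bs$.

  The limit solves the Euler--Lagrange equations of $I$ together with
  \eqref{eq:gauss}, which is the equation for the radial component of
  $A$. Therefore, the fields \eqref{eq:ansatz} solve the full
  equations for $x\neq0$. They belong to $H^1_{\mathrm{loc}}(\R^3)$,
  and a point has zero capacity, so they are a weak solution on
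  $\R^3$. Such solutions are smooth in a suitable gauge
  \cite{uhlenbeck82,jaffe80}.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

It remains to carry out the unfolding described in Section
\ref{sec:amplitude}. The set of spheres on which $\Phi$ is orthogonal
to the ground state need not be a curve, so we argue with connected
components of a sublevel set of the energy.

\begin{proof}[Proof of Theorem \ref{thm:path}]
  Let $(A_s,\Phi_s)$ be the given path. By Sard's theorem, after a
  small perturbation supported in $\{|\Phi_s|\leq\frac12\}$ we may
  assume that $0$ is a regular value of the map
  $(s,x)\mapsto\Phi_s(x)\in\R^4$, and that $E\leq c_0<c$ along the
  path. This map has finitely many zeros. On the boundary of a large
  cylinder in $[0,1]\times\R^3$ it equals $1$, except on the face
  $s=1$, where it has degree $n$. Hence the signed count of its zeros
  is $\pm n$.

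  \medskip
  \textit{Step 1: The spheres of orthogonality.}\\
  For $p=(s,y,r)\in[0,1]\times\R^3\times[0,\infty)$, let
  $(A^p,\Phi^p)$ be the pullback of $(A_s,\Phi_s)$ by
  $\omega\mapsto y+r\omega$, and let $\alpha(p)$ be the amplitude of
  $A^p$. Over the open set $\mathcal U:=\{\alpha>0\}$, the ground
  states form a smooth quaternionic line bundle, and thus an oriented
  real vector bundle of rank four. It has the section
  $\Sigma(p):=\Pi\Phi^p$. The set $\mathcal U$ contains $\{r=0\}$,
  where the ground states are the constants and
  $\Sigma(s,y,0)=\Phi_s(y)$. Let $Z$ be the closure of the zero set of
  $\Sigma$ in $[0,1]\times\R^3\times[0,\infty)$. It does not meet
  $\{s=0\}$ or $\{s=1\}$.

  We claim that $Z$ is compact. If the sphere of $p$ misses the ball
  that contains the supports of the fields, then $\Sigma(p)=1$. If it
  meets this ball and $r$ is large, then $(A^p,\Phi^p)=(0,1)$ outside
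  of a cap of radius $O(1/r)$. A logarithmic cutoff provides a real
  function $f$ that vanishes on the cap and satisfies
  $\|Df\|+\|f-1\|\to0$ as $r\to\infty$. Then $\lambda_1\to0$, and
  $\lambda_2\geq\frac12$ gives $\|f-\Pi f\|^2\leq2\|Df\|^2\to0$. Since
  also $\|\Phi^p-f\|\to0$, we get $\|\Sigma(p)\|\to1$, uniformly in
  $s$ and $y$. This proves the claim.

  \medskip
  \textit{Step 2: Unfolding.}\\
  For $p=(s,y,r_0)\in Z$, let $(\alpha,h,\chi)$ be the triple of
  Proposition \ref{prop:symmetrize} for $(A_s,\Phi_s)$ and the center
  $y$. We set
  \begin{align}
    \theta_p(r):=
    \begin{cases}
      \chi(r)&\text{if }r\leq r_0,\\
      \pi-\chi(r)&\text{if }r>r_0,
    \end{cases}
    \qquad\quad \mathsf C_p:=\mathsf C(\alpha,h,\theta_p).
  \end{align}
  If $r_0>0$, then either $\alpha(r_0)=0$ or $\chi(r_0)=\frac\pi2$. In
  all cases, the triple $(\alpha,h,\theta_p)$ is therefore admissible
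  and depends continuously on $p\in Z$. It has the same value of
  $\widehat I$ as $(\alpha,h,\chi)$. By Lemma \ref{lem:reconstruct}
  and Proposition \ref{prop:symmetrize}, the map
  $p\mapsto\mathsf C_p$ is continuous in the uniform norm, and
  $E(\mathsf C_p)\leq c_0$.

  Let $\mathcal O$ be the set of smooth, spherically symmetric
  configurations with $E<c$ that equal $(0,1)$ outside of a fixed
  large ball. It is an open subset of an affine space with the $C^1$
  norm, so any two points in the same component are joined by a smooth
  path in $\mathcal O$. To each symmetric Lipschitz configuration with
  $E\leq c_0$ and smaller support we assign the component of
  $\mathcal O$ that contains all of its sufficiently fine radial
  mollifications. Since $E$ is convex in the derivatives,
  mollification at scale $\epsilon$ raises the energy by at most
  $o(1)$ as $\epsilon\to0$, uniformly under common bounds on the
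  Lipschitz constants and the supports. For fixed $\epsilon$, it is
  continuous from the uniform norm to $C^1$. Hence the component is
  well defined, and by Lemma \ref{lem:reconstruct} it is locally
  constant along continuous families of admissible triples with
  $\widehat I\leq c_0$.

  If $r_0=0$, then $|\theta_p-\pi|\leq\frac\pi2$, and by Lemma
  \ref{lem:contract} the component of $\mathsf C_p$ is that of
  $\mathsf v_1$. If $\alpha(p)=0$, we may subtract $\pi$ from
  $\theta_p$ on $(r_0,\infty)$ without changing $\mathsf C_p$. The new
  angle has modulus at most $\frac\pi2$, so the component of
  $\mathsf C_p$ is that of $\mathsf v_0$.

  \medskip
  \textit{Step 3: The degree argument.}\\
  Suppose that $\mathsf v_0$ and $\mathsf v_1$ lie in different
  components of $\mathcal O$. Let $Z_1$ be the set of $p\in Z$ for
  which $\mathsf C_p$ has the component of $\mathsf v_1$. By Step 2,
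  it is open and closed in $Z$, it contains $Z\cap\{r=0\}$, and it is
  contained in $\mathcal U$. Thus it has an open neighborhood
  $\mathcal V$ whose closure is compact in $\mathcal U\cap\{0<s<1\}$
  and contains no other zeros of $\Sigma$.

  The section $\Sigma$ is transverse to the zero section near
  $\{r=0\}$. By a small perturbation supported in a compact subset of
  $\mathcal V\cap\{r>0\}$, we make it transverse throughout
  $\mathcal V$. Its zero set in $\mathcal V$ is then a compact
  oriented one-manifold, whose boundary consists of all the zeros of
  $(s,x)\mapsto\Phi_s(x)$. Their signed count must vanish, which
  contradicts $n\neq0$. Hence $\mathsf v_0$ and $\mathsf v_1$ are
  joined by a smooth path in $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Theorem \ref{thm:path} gives $\Bs\leq B_n$ for all $n\neq0$. For the
  converse, let $c>\Bs$. By Theorem \ref{thm:path} there is a path of
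  degree $\pm1$ with $E<c$, and the pullback by $x\mapsto-x$ reverses
  the sign of the degree. Concatenating $|n|$ gauge transforms of such
  a path, we obtain a path of degree $n$ with $E<c$. Thus
  $B_n\leq\Bs$. The remaining assertions are contained in Proposition
  \ref{prop:pass}.
\end{proof}

\end{document}
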